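\documentclass[reqno]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,titlesec,parskip}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{ltheorem}{Theorem}
\renewcommand{\theltheorem}{\Alph{ltheorem}}
\newtheorem{lcorollary}[ltheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\titleformat{\subsection}[runin]{\bfseries}{}{0pt}{}[.]
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Ps}{\mathcal{P}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\LG}{\mathcal{L}G}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\re}{\operatorname{Re}}

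\title{Weak type $(1,1)$ for free Hilbert transforms\\ and H\"older multipliers on hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the free Hilbert transforms of Mei and Ricard are of weak type $(1,1)$ on every amalgamated free product of semifinite von Neumann algebras. The same holds for all Fourier multipliers on unimodular groups that satisfy Cotlar's identity. It follows that the $L^p$-norms of these operators are of order at most $p^2/(p-1)$, which is optimal. We then turn to Gromov hyperbolic groups, where no such identity is assumed. We show that every function that is H\"older continuous on the Gromov compactification, with any positive exponent, is a Fourier multiplier of weak type $(1,1)$.

\vskip5pt
\noindent\textbf{Keywords.} Hilbert transform; Fourier multipliers; von Neumann algebras; free products; hyperbolic groups; H\"older classes.
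\end{abstract}

\section*{\bf Introduction}

The Hilbert transform $H$ on the circle is the Fourier multiplier whose symbol is the sign function on $\ZZ$. It is unbounded on $L^1$, but it satisfies Kolmogorov's inequality \cite{Ko}
\begin{equation}\label{eq:Kol}
 \|Hf\|_{1,\infty}:=\sup_{t>0}\,t\,\big|\{|Hf|>t\}\big|\le C\,\|f\|_1 .
\end{equation}
Our goal is to prove \eqref{eq:Kol} when $\ZZ$ is replaced by a free product or by a hyperbolic group $G$. The circle is then replaced by the von Neumann algebra $\LG$, and the sign of an integer by the direction in which a group element leaves the identity.

Our starting point is the work of Gonz\'alez-P\'erez \cite{GP}, which belongs to the program of building a theory of singular integrals on von Neumann algebras. He introduced H\"older classes associated with a Markovian semigroup, and showed that they are preserved by Riesz transforms, under a curvature condition, and by certain Fourier multipliers $T_m:\lambda_g\mapsto m(g)\lambda_g$. His multiplier theorem asks the dyadic pieces of $m$ to be bounded in a Sobolev space over $L^2(G)$, so it does not reach symbols which, like the sign, do not decay. For $1<p<\infty$ there are now several multiplier theorems, see for instance \cite{JMP,MRX,CGPT}. The known weak type $(1,1)$ estimates include subdiagonal algebras \cite{Ra}, operator-valued Calder\'on--Zygmund theory \cite{Pa} and, recently, H\"ormander--Mikhlin Schur multipliers \cite{Ti}. However, the standard transference from Schur multipliers to Fourier multipliers requires $G$ to be amenable.

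The basic singular integral of the nonamenable theory is the free Hilbert transform. Let $\M=\ast_{\B}\M_n$ be an amalgamated free product of semifinite von Neumann algebras, taken with respect to trace-preserving conditional expectations onto $\B$. Given scalars $|\varepsilon_n|\le1$, the operator $H_\varepsilon$ vanishes on $\B$ and acts on reduced words by
\[
 H_\varepsilon(a_1a_2\cdots a_k)=\varepsilon_{n}\,a_1a_2\cdots a_k\qquad\text{when }a_1\in\M_n .
\]
For free groups, Ozawa \cite{Oz} proved that the projection onto the words with a given first letter is bounded on $L^4$. Mei and Ricard \cite{MR} proved that $H_\varepsilon$ is bounded on $L^p$ for all $1<p<\infty$. Their theorem has been used to prove asymptotic freeness in ultraproducts \cite{HI}, and it has been extended to graph products \cite{LX}. The proof passes from $p$ to $2p$ by a free form of Cotlar's identity, and gives constants of order $p^{\log_2(1+\sqrt2)}$ for large $p$. That induction does not reach $p=1$. To our knowledge the endpoint has remained open since \cite{MR}, already for the free group $\FF_2$.

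\begin{ltheorem}\label{thm:A}
There is an absolute constant $C$ such that, for every $\M=\ast_\B\M_n$ and $\varepsilon$ as above,
\[
 \big\|H_\varepsilon:L^1(\M)\to L^{1,\infty}(\M)\big\|\le C,
 \qquad
 \big\|H_\varepsilon:L^p(\M)\to L^p(\M)\big\|\le C\,\frac{p^2}{p-1}\quad(1<p<\infty).
\]
\end{ltheorem}

The statement contains its own matrix amplifications. Neither estimate can be improved in order, since on the powers of $ab$ in $\FF_2=\langle a\rangle\ast\langle b\rangle$ the operator $H_{(1,-1)}$ is the classical Hilbert transform.

Gonz\'alez-P\'erez, Parcet and Xia \cite{GPX} identified the condition on a symbol which makes Cotlar's argument work, and deduced $L^p$-bounds for groups acting on tree-like spaces. The same condition gives the endpoint.

\begin{ltheorem}\label{thm:B}
Let $G$ be a second countable unimodular group and $G_0$ a closed subgroup. Let $m:G\to\CC$ be bounded, measurable and left $G_0$-invariant, and assume that
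\begin{equation}\label{eq:Cot}
 \big(m(g^{-1})-m(h)\big)\big(m(gh)-m(g)\big)=0
\end{equation}
for almost every $(g,h)\in(G\setminus G_0)\times G$. Then, with $C$ absolute,
\[
 \big\|T_m:L^1(\LG)\to L^{1,\infty}(\LG)\big\|\le C\,\|m\|_\infty .
\]
The same bound holds with matrix coefficients.
\end{ltheorem}

Identity \eqref{eq:Cot} reflects the fact that removing a point disconnects a tree. The boundary of a hyperbolic group may be connected, and then continuous functions on it are the natural replacement for signs. Let $G$ be hyperbolic, with word length $|\cdot|$ and Gromov product $(g|h)=\frac12(|g|+|h|-|g^{-1}h|)$. For $\alpha>0$ put
\[
 \|m\|_{\Lambda_\alpha}=\|m\|_\infty+\sup_{g\neq h}\,e^{\alpha(g|h)}\,|m(g)-m(h)| .
\]
For small $\alpha$ this is a H\"older norm for a visual metric on $G\cup\partial G$, and every H\"older function on $\partial G$ is the boundary value of such an $m$. In contrast with \cite{GP}, the H\"older condition is now placed on the symbol.

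\begin{ltheorem}\label{thm:C}
Let $G$ be a hyperbolic group and $\alpha>0$. Then
\[
 \big\|T_m:L^1(\LG)\to L^{1,\infty}(\LG)\big\|\lesssim_{(G,\alpha)}\|m\|_{\Lambda_\alpha}.
\]
Consequently $\|T_m:L^p(\LG)\to L^p(\LG)\|\lesssim_{(G,\alpha)}\frac{p^2}{p-1}\|m\|_{\Lambda_\alpha}$ for $1<p<\infty$.
\end{ltheorem}

No relation between $\alpha$ and the dimension of $\partial G$ is required. The theorem includes hyperbolic groups with property (T), all of whose actions on trees have fixed points. We do not know an earlier proof of the $L^p$-bounds in this generality. They extend to all hyperbolic groups a compactness property which was the motivation for \cite{Oz} in the free case.

\begin{lcorollary}\label{cor:D}
Let $G$ be hyperbolic, $\|m\|_{\Lambda_\alpha}<\infty$ and $2<p<\infty$. For every $a\in\LG$ the commutator $f\mapsto T_m(fa)-T_m(f)\,a$ is compact from $L^p(\LG)$ to $L^2(\LG)$.
\end{lcorollary}

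Let us describe the method. Write $f=x^*y$ with $x,y\in L^2$. The difference between $H(x^*y)$ and the integrable operator $H(x^*)y$ is a paraproduct $\pi$, which collects the products in which the left word is completely cancelled. The complex-variable proof of \eqref{eq:Kol}, and its subdiagonal version \cite{Ra}, work with the resolvent of an analytic function with positive real part. Our $\pi$ need not have positive real part in $\M$. After polarization, it does have positive real part as an operator of \emph{concatenation} of words. This kind of positivity is familiar from Popescu's free pluriharmonic functions \cite{Po}. The resulting resolvent is controlled in $L^2(\M)$ only, and we show that this is enough to bound the distribution function of $\pi$. For hyperbolic groups we concatenate paths in Cannon's automaton.

\section{\bf Preliminaries}

\subsection*{Weak $L^1$-spaces}
Throughout, $\M$ is a von Neumann algebra with a normal semifinite faithful trace $\tau$. We refer to \cite{FK,PX} for the spaces $L^p=L^p(\M)$. Inner products are linear in the second variable. For a $\tau$-measurable $f$ put
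\[
 d_f(t)=\tau\big(\chi_{(t^2,\infty)}(ff^*)\big),\qquad \|f\|_{1,\infty}=\sup_{t>0}t\,d_f(t).
\]
We use the same notation for a row $r=(r_1,\dots,r_n)$, with $rr^*=\sum r_kr_k^*$. The $L^2$-norm of a row or a matrix is the $\ell^2$-sum of the $L^2$-norms of its entries.

Recall from \cite{FK} that $d_{f+g}(s+t)\le d_f(s)+d_g(t)$, and that $ff^*\le c^2rr^*$ implies $d_f(ct)\le d_r(t)$. The first inequality shows that $\|\cdot\|_{1,\infty}$ is lower semicontinuous for convergence in $L^2$. Optimizing in $s$ and $t$, it also gives
\begin{equation}\label{eq:tri}
 \Big\|\sum_nf_n\Big\|_{1,\infty}^{1/2}\le\sum_n\|f_n\|_{1,\infty}^{1/2}
\end{equation}
for finite sums, and hence for series that converge in $L^2$.

An operator $T$ bounded on $L^2$ is of \emph{weak type} $(1,1)$ with constant $K$ if $\|Tf\|_{1,\infty}\le K\|f\|_1$ on $L^1\cap L^2$. It then extends to $L^1$. If $T$ and $T^*$ have weak type constants and $L^2$-norms at most $K$, Marcinkiewicz interpolation and duality give $\|T:L^p\to L^p\|\le CKp^2/(p-1)$. The classes of operators in Theorems \ref{thm:A}--\ref{thm:C} are closed under adjoints, so only the weak type estimates need a proof.

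\begin{lemma}\label{lem:bil}
Let $\Ss\subset\M\cap L^2$ be a subspace dense in $L^2$, and let $T$ be bounded on $L^2$. If
\[
 \|T(uv)\|_{1,\infty}\le K\|u\|_2\|v\|_2\qquad(u,v\in\Ss),
\]
then $T$ is of weak type $(1,1)$ with constant $K$.
\end{lemma}

\begin{proof}
By lower semicontinuity the inequality extends first to $u\in\Ss$, $v\in L^2$, and then to $u\in L^2$, $v\in\M\cap L^2$. Given $f=U|f|\in L^1\cap L^2$, take $v_n=|f|^{1/2}\chi_{[0,n]}(|f|)$ and $u_n=Uv_n$. Then $u_nv_n\to f$ in $L^2$ and $\|u_n\|_2\|v_n\|_2\le\|f\|_1$.
\end{proof}

\subsection*{A resolvent argument}
All our weak type estimates come from the next two lemmas. The first takes place in a Hilbert space.

\begin{lemma}\label{lem:res}
Let $A:\K\to\K$ and $B:\K\to\K'$ be bounded operators between Hilbert spaces, with
\[
 \|Bw\|^2\le2\re\langle w,Aw\rangle\qquad(w\in\K).
\]
For every $x\in\K'$ and $t>0$ there is $w\in\K$ such that
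\[
 B^*x=tw+Aw,\qquad \|w\|^2\le\frac{\|x\|^2}{2t}.
\]
\end{lemma}

\begin{proof}
The real part of $t+A$ is at least $t$, so $t+A$ is invertible. For $w=(t+A)^{-1}B^*x$ we have
\[
 t\|w\|^2+\tfrac12\|Bw\|^2\le\re\langle w,B^*x\rangle=\re\langle Bw,x\rangle\le\tfrac12\|Bw\|^2+\tfrac12\|x\|^2.\qedhere
\]
\end{proof}

The second turns a resolvent equation into a distributional estimate. No bound on the operator norm of $W$ is needed.

\begin{lemma}\label{lem:key}
Let $r$ be a row with $n$ entries in $\M$. Suppose that
\[
 r=\rho+rW,
\]
where the row $\rho$ and the $n\times n$ matrix $W$ have entries in $L^2$. Then, for every $t>0$,
\[
 d_r(t)^{1/2}\le t^{-1}\|\rho\|_2+\|W\|_2 .
\]
\end{lemma}

\begin{proof}
Let $e=\chi_{(t^2,\infty)}(rr^*)$ and $a=e\,(rr^*)^{-1/2}$, so that $\|a\|\le1/t$. The row $U=ar$ satisfies $UU^*=e$, hence it is a contraction with $\|U\|_2^2=d_r(t)$. Take $L^2$-norms in the identity $U=a\rho+UW$.
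\end{proof}

\section{\bf Basic definitions}

We isolate the structure that is common to Theorems \ref{thm:A} and \ref{thm:B}. In this section and the next, the indices $i,j,k,l$ run over $\{+,-\}$. One should think of $\Ss_{ij}$ as the span of the words which begin on side $i$ and end on side $j$.

\begin{definition}\label{def:cot}
Let $\Ss\subset\M\cap L^2$ be a $*$-algebra which is dense in $L^2$. A \emph{Cotlar decomposition} is a decomposition
\[
 \Ss=\Ss_0\oplus\bigoplus_{i,j}\Ss_{ij}
\]
into subspaces that are orthogonal in $L^2$ and satisfy
\begin{enumerate}[label={\rm(\Roman*)}]
 \item $\Ss_{ij}^*=\Ss_{ji}$;
 \item $\Ss_{ij}\,\Ss_{kl}\subset\Ss_{il}$ whenever $j\ne k$;
 \item $\Ss_0$ is a $*$-algebra and $\Ss_0\,\Ss_{ij}\subset\Ss_{ij}$.
\end{enumerate}
It is \emph{pure} if $\Ss_0=\{0\}$.
\end{definition}

Taking adjoints in (III) gives $\Ss_{ij}\Ss_0\subset\Ss_{ij}$. For $x\in L^2$, let $x_{ij}$ and $Ex$ be its orthogonal projections onto the closures of $\Ss_{ij}$ and $\Ss_0$. Put
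\[
 L_ix=\sum_jx_{ij},\qquad R_jx=\sum_ix_{ij}.
\]
Thus $(R_jx)^*=L_j(x^*)$. The associated Hilbert transform is $L_+-L_-$.

\begin{theorem}\label{thm:abs}
For every Cotlar decomposition, $L_+$ and $L_-$ are of weak type $(1,1)$ with an absolute constant.
\end{theorem}

For a pure decomposition we define the \emph{concatenation} and the \emph{paraproduct} by
\[
 x\star w=\sum_jR_jx\cdot L_{-j}w,\qquad
 \pi(x,y)=\sum_jL_{-j}\big((R_jx)^*\,y\big).
\]
For $x\in\Ss$ both are bounded operators on $L^2$ in the second variable, and they are adjoint to each other:
\begin{equation}\label{eq:adj}
 \langle\pi(x,y),w\rangle=\langle y,x\star w\rangle .
\end{equation}

\section{\bf Weak type bounds for the Hilbert transforms}

\subsection*{Positivity of the paraproduct}
In this subsection the decomposition is pure. We begin with the form that the identity of Mei and Ricard takes in our setting.

\begin{lemma}\label{lem:cot}
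If $x\in R_j\Ss$ and $y\in R_k\Ss$, then $(x^*y)_{-j,-k}=0$.
\end{lemma}

\begin{proof}
Let $z\in\Ss_{-j,-k}$. By (II), $xz\in R_{-k}\Ss$. Hence $\langle z,x^*y\rangle=\langle xz,y\rangle=0$.
\end{proof}

\begin{proposition}\label{prp:pos}
Let $x\in\Ss$ and $\pi=\pi(x,x)$. For every $w\in L^2$,
\[
 \|x\star w\|_2^2=2\re\langle w,\pi\star w\rangle .
\]
\end{proposition}

\begin{proof}
Since $\pi\in\Ss$, both sides are continuous in $w$, and we may take $w\in\Ss$. Write
\[
 w_j=L_{-j}w,\qquad z^{jk}=(R_jx)^*R_kx .
\]
Then
\begin{equation}\label{eq:four}
 \|x\star w\|_2^2=\sum_{j,k}\ \sum_{a,b\in\{+,-\}}\tau\big(w_j^*\,(z^{jk})_{ab}\,w_k\big).
\end{equation}
Two of the four choices of $(a,b)$ contribute nothing. For $(a,b)=(-j,-k)$ this is Lemma \ref{lem:cot}. For $(a,b)=(j,k)$, traciality and orthogonality give
\[
 \tau\big(w_j^*(z^{jk})_{jk}w_k\big)=\tau\big((z^{jk})_{jk}\,(w_kw_j^*)_{kj}\big),
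\]
and $(w_kw_j^*)_{kj}=0$ by Lemma \ref{lem:cot} applied to $w_k^*\in R_{-k}\Ss$ and $w_j^*\in R_{-j}\Ss$.

Lemma \ref{lem:cot} also shows that $\pi=\sum_{j,k}(z^{jk})_{-j,k}$, so that $\pi_{-j,k}=(z^{jk})_{-j,k}$. By (II) the product $\pi_{-j,k}w_k$ lies in $L_{-j}\Ss$. Therefore
\[
 \langle w,\pi\star w\rangle=\sum_{j,k}\tau\big(w_j^*\,(z^{jk})_{-j,k}\,w_k\big),
\]
which is the contribution of $(a,b)=(-j,k)$ to \eqref{eq:four}. Since $(z^{jk})_{j,-k}$ is the adjoint of $(z^{kj})_{-k,j}$, the contribution of $(a,b)=(j,-k)$ is the complex conjugate of this number.
\end{proof}

\begin{proposition}\label{prp:para}
For $x,y\in\Ss$ we have $\|\pi(x,y)\|_{1,\infty}\le C\|x\|_2\|y\|_2$, with $C$ absolute.
\end{proposition}

\begin{proof}
First let $\pi=\pi(x,x)$ and fix $t>0$. Apply Lemma \ref{lem:res} to $Aw=\pi\star w$ and $Bw=x\star w$. Its hypothesis is Proposition \ref{prp:pos}, and $B^*x=\pi$ by \eqref{eq:adj}. We obtain $w\in L^2$ with
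\[
 \pi=tw+\pi\star w,\qquad\|w\|_2^2\le\frac{\|x\|_2^2}{2t}.
\]
Apply $R_l$ to this equation. By (II) and continuity,
\[
 R_l\pi=t\,R_lw+\sum_kR_k\pi\cdot w_{-k,l}.
\]
This has the form $r=\rho+rW$, where
\[
 r=(R_l\pi)_l,\qquad\rho=(tR_lw)_l,\qquad W=(w_{-k,l})_{k,l}.
\]
By orthogonality, $\|\rho\|_2=t\|w\|_2$ and $\|W\|_2=\|w\|_2$. Lemma \ref{lem:key} gives
\[
 d_r(t)\le4\|w\|_2^2\le\frac{2\|x\|_2^2}{t}.
\]
Since $\pi=R_+\pi+R_-\pi$, we have $\pi\pi^*\le2rr^*$. Hence $\|\pi(x,x)\|_{1,\infty}\le2\sqrt2\,\|x\|_2^2$.

In general, normalize $\|x\|_2=\|y\|_2=1$ and apply \eqref{eq:tri} to the polarization identity
\[
 \pi(x,y)=\frac14\sum_{\zeta^4=1}\bar\zeta\;\pi(x+\zeta y,\,x+\zeta y).\qedhere
\]
\end{proof}

\subsection*{Proof of the weak type bound}
We now pass from the paraproduct to the projections, and then remove the purity assumption.

\begin{proof}[Proof of Theorem \ref{thm:abs}]
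Assume first that the decomposition is pure. For $u,v\in\Ss$, split $u=L_iu+L_{-i}u$ and use $L_i=1-L_{-i}$ on the first term. This gives
\begin{align*}
 L_i(uv)&=(L_iu)v-L_{-i}\big((L_iu)v\big)+L_i\big((L_{-i}u)v\big)\\
 &=(L_iu)v+\pi(x,v),\qquad\text{where }x=(L_{-i}u-L_iu)^*.
\end{align*}
The first summand has $L^1$-norm at most $\|u\|_2\|v\|_2$, and $\|x\|_2=\|u\|_2$. Proposition \ref{prp:para} and Lemma \ref{lem:bil} prove the theorem in this case.

For the general case we split $\Ss_0$ with the help of the classical Hilbert transform. Let $\F_\pm$ be the algebra of functions on $\RR$ whose Fourier transform is bounded, compactly supported, and vanishes outside $\RR_\pm$. Then $\F=\F_+\oplus\F_-$ is a $*$-algebra, dense in $L^2(\RR)$, and $\F_+^*=\F_-$. In $\M\,\overline\otimes\,L^\infty(\RR)$ consider the algebraic tensor product $\Ss\otimes\F$ and its subspaces
\[
 \widetilde\Ss_{ii}=\Ss_{ii}\otimes\F,\qquad
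 \widetilde\Ss_{i,-i}=(\Ss_{i,-i}\otimes\F)\oplus(\Ss_0\otimes\F_i).
\]
They form a pure Cotlar decomposition. Indeed, the only new inclusions needed for (II) are
\[
 (\Ss_0\otimes\F_i)\,\widetilde\Ss_{il}\subset\widetilde\Ss_{il}
\]
and their adjoints. These follow from (III) and $\F_i\F_i\subset\F_i$.

The new projections are $\widetilde L_i=L_i\otimes1+E\otimes P_i$, where $P_\pm$ are the Riesz projections on $L^2(\RR)$. Choose the sign in $\phi(z)=(z\pm\sqrt{-1})^{-2}$ so that $P_i\phi=0$. Then $\widetilde L_i(f\otimes\phi)=L_if\otimes\phi$. Since $|\phi|\ge\frac12$ on $[-1,1]$, the pure case gives
\[
 \|L_if\|_{1,\infty}\le\|L_if\otimes\phi\|_{1,\infty}\le C\|\phi\|_1\|f\|_1.\qedhere
\]
\end{proof}

\section{\bf Examples}

\subsection*{Amalgamated free products}
Let the algebras $\M_n$ contain a common von Neumann subalgebra $\B$, on which their traces agree and are semifinite. Let $E$ denote the trace-preserving conditional expectation from $\M=\ast_\B\M_n$ onto $\B$. A \emph{reduced word} is a product $a_1\cdots a_k$ with
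\[
 k\ge1,\qquad a_\nu\in\M_{n_\nu}\cap L^2,\qquad Ea_\nu=0,\qquad n_\nu\ne n_{\nu+1}.
\]
Together with $\Ss_0=\B\cap L^2$, the reduced words span a $*$-algebra $\Ss$ which is dense in $L^2(\M)$. Words with different index sequences are orthogonal to each other, and all of them are orthogonal to $\Ss_0$.

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $J$ be a set of indices. Give the sign $+$ to the indices in $J$ and the sign $-$ to the others. Let $\Ss_{ij}$ be the span of the reduced words for which $n_1$ has sign $i$ and $n_k$ has sign $j$. Properties (I) and (III) are clear. Property (II) holds because the product of two reduced words is reduced when the two adjacent indices differ. For this decomposition $L_+=H_{\chi_J}$. By Theorem \ref{thm:abs}, $H_{\chi_J}$ is of weak type $(1,1)$ with an absolute constant.

If $0\le\varepsilon_n\le1$, binary expansion gives sets $J_k$ with $H_\varepsilon=\sum_{k\ge1}2^{-k}H_{\chi_{J_k}}$, and \eqref{eq:tri} applies. A general $\varepsilon$ is a combination of four such sequences with coefficients of modulus one.
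\end{proof}

\subsection*{Group von Neumann algebras}
Let $G$ be unimodular. We equip $\LG$ with the Plancherel trace, so that $F\mapsto\lambda(F)=\int_GF(g)\lambda_g\,dg$ extends to a unitary from $L^2(G)$ onto $L^2(\LG)$. The multiplier with symbol $m$ is given by $T_m\lambda(F)=\lambda(mF)$.

\begin{proof}[Proof of Theorem \ref{thm:B}]
Condition \eqref{eq:Cot} is the implication
\begin{equation}\label{eq:imp}
 m(g^{-1})\ne m(h)\ \Longrightarrow\ m(gh)=m(g).
\end{equation}
It is inherited by $\varphi\circ m$ for every Borel function $\varphi$, and so is left $G_0$-invariance. By binary expansion and \eqref{eq:tri}, we may therefore assume that $m$ takes only the values $\pm1$. We may also assume that both values are taken on sets of positive measure.

We first note that $m$ is right $G_0$-invariant almost everywhere. Fix $\gamma\in G_0$ and apply \eqref{eq:imp} to the pairs $(g,h)$ and $(g\gamma,\gamma^{-1}h)$. By left invariance the two premises are the same, and they hold for a set of $h$ of positive measure. Hence
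\begin{equation}\label{eq:right}
 m(g\gamma)=m(g)\qquad\text{for almost every }g\notin G_0 .
\end{equation}

Put $G_{ij}=\{g\notin G_0:m(g)=i,\ m(g^{-1})=j\}$. Let $\Ss$ consist of the operators $\lambda(F)$ with $F$ bounded and compactly supported. Let $\Ss_0$ and $\Ss_{ij}$ correspond to the functions $F$ that vanish outside $G_0$ and $G_{ij}$ respectively. Property (I) holds because $G_{ij}^{-1}=G_{ji}$. Property (III) follows from left invariance and \eqref{eq:right}.

For (II), let $j\ne k$. For almost every $(g,h)\in G_{ij}\times G_{kl}$ we can apply \eqref{eq:imp} to $(g,h)$ and to $(h^{-1},g^{-1})$. This gives $m(gh)=i$ and $m((gh)^{-1})=l$. Moreover $gh\notin G_0$ for almost every such pair. Indeed, by \eqref{eq:right} and Fubini's theorem, the set of pairs with $h\in g^{-1}G_0$ and $m(h)\ne m(g^{-1})$ is null. Thus $gh\in G_{il}$ almost everywhere, and (II) follows.

Finally, $T_m=L_+-L_-+m(e)(1-L_+-L_-)$, so Theorem \ref{thm:abs} applies. Tensoring the decomposition with $M_n(\CC)$ gives the estimate with matrix coefficients.
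\end{proof}

For instance, let a countable group $G$ act on a real tree, and let $G_0$ be the stabilizer of a point $o$. Suppose that $m$ is left $G_0$-invariant and that, for $g\notin G_0$, the value $m(g)$ depends only on the branch at $o$ that contains $go$. If $m(g^{-1})\ne m(h)$, then $o\in[g^{-1}o,ho]$. Hence $go\in[o,gho]$, and \eqref{eq:Cot} holds, as observed in \cite{GPX}. In particular Theorem \ref{thm:B} covers every bounded function of the first letter $a_n^{\pm1}$ on a free group of countable rank.

\section{\bf H\"older multipliers}

In this section $G$ is a hyperbolic group with a fixed finite symmetric generating set, and $d(g,h)=|g^{-1}h|$. Constants may depend on these data and on $\alpha$, but on nothing else.

\subsection*{Hyperbolic groups}
We will use three standard facts.
\begin{enumerate}[label={\rm(H\arabic*)}]
\item \emph{Thin triangles} \cite[Chapter 2]{GH}. There is an integer $\delta$ with the following property. Given geodesics from $e$ to $g$ and from $e$ to $h$, and an integer $0\le n\le(g|h)$, their vertices at distance $n$ from $e$ are at distance at most $\delta$ from each other.
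\item \emph{Cannon's automaton} \cite{Ca}, \cite[Chapter 9]{GH}. There is a finite directed graph, with edges labelled by generators and with a distinguished vertex $*$, such that multiplying the labels is a length-preserving bijection from the paths starting at $*$ onto $G$.
\item \emph{Rapid decay} \cite{Jo,dlH}. There are $C$ and $N$ such that $\|a*b\|_2\le C(n+1)^N\|a\|_2\|b\|_2$ whenever $a,b\in\ell^2(G)$ and $a$ is supported in the ball of radius $n$.
\end{enumerate}

\begin{lemma}\label{lem:geo}
Let $\kappa=2\delta+1$.
\begin{enumerate}[label={\rm(\roman*)}]
\item If every vertex of a geodesic from $e$ to $z$ is at distance at least $|s|$ from $s$, then $|s^{-1}z|\ge|s|+|z|-\kappa$.
\item For given $z$ and $k$, there are at most $C$ factorizations $z=uv$ with $|u|=k$ and $|u|+|v|\le|z|+\kappa$. The same holds with $|v|=k$ in place of $|u|=k$.
\end{enumerate}
\end{lemma}

\begin{proof}
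For (i), let $z_n$ be the vertex of the geodesic at distance $n=\lfloor(s|z)\rfloor$ from $e$. By (H1), $|s|\le d(s,z_n)\le|s|-n+\delta$. Hence $n\le\delta$ and $2(s|z)\le\kappa$, which is the claim.

For (ii), fix a geodesic from $e$ to $z$ and let $n=\max\{0,k-\kappa\}$. The hypothesis gives $(u|z)\ge n$. By (H1), $u$ lies in the ball of radius $\kappa+\delta$ about $z_n$. The second assertion follows by taking inverses.
\end{proof}

\subsection*{Concatenation of paths}
Let $V$ be the vertex set of the graph in (H2). We may assume that every vertex can be reached from $*$. Let $\Ps$ be the set of all finite paths, including one path of length zero at each vertex. For $p\in\Ps$ we write $p_-$ and $p_+$ for its initial and final vertices, $|p|$ for its length, and $[p]\in G$ for the product of its labels. Whenever we write $pq$, it is understood that $p_+=q_-$. By prefixing a fixed path from $*$ to $p_-$, we see from (H2) that
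\begin{equation}\label{eq:inj}
 \big|[p]\big|=|p|\qquad\text{and}\qquad p\mapsto(p_-,[p])\ \text{is injective on }\Ps .
\end{equation}

For matrix-valued functions on $\Ps$ put
\[
 (\xi\star\eta)(p)=\sum_{p=qq'}\xi(q)\,\eta(q').
\]
Let $I$ be a finite set and $\K=\ell^2(\Ps;M_I)$, where matrices carry the Hilbert--Schmidt norm. Given a row $X=(X_i)_{i\in I}$ of finitely supported functions on $\Ps$, define $\pi\in\K$ by
\begin{equation}\label{eq:pi}
 \pi(q)=\sum_pX(p)^*X(pq),\qquad\text{that is,}\qquad\pi_{ii'}(q)=\sum_p\overline{X_i(p)}\,X_{i'}(pq).
\end{equation}
This function is finitely supported. The next proposition replaces Proposition \ref{prp:pos}.

\begin{proposition}\label{prp:path}
Let $\|X\|^2=\sum_i\|X_i\|_2^2$.
\begin{enumerate}[label={\rm(\roman*)}]
\item For every $j\ge0$ we have $\sum_{|q|=j}\sum_{i,i'}|\pi_{ii'}(q)|^2\le\|X\|^4$.
\item For every $t>0$ there is $w\in\K$ with $\pi=tw+\pi\star w$ and $\|w\|^2\le\|X\|^2/2t$.
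\end{enumerate}
\end{proposition}

\begin{proof}
By the Cauchy--Schwarz inequality, $|\pi_{ii'}(q)|^2\le\|X_i\|_2^2\sum_p|X_{i'}(pq)|^2$. A path has at most one factorization $pq$ with $|q|=j$, so (i) follows.

For (ii), let $Aw=\pi\star w$ and $Bw=X\star w$. These operators are bounded, and $B^*X=\pi$ by \eqref{eq:pi}. We have
\[
 \|X\star w\|^2=\sum_{pq=p'q'}\operatorname{tr}\big(w(q')^*X(p')^*X(p)\,w(q)\big).
\]
In each term, one of $p$ and $p'$ is a prefix of the other. If $p=p'u$ then $q'=uq$, and these terms add up to
\[
 \sum_{u,q}\operatorname{tr}\big(w(uq)^*\pi(u)\,w(q)\big)=\langle w,\pi\star w\rangle .
\]
The terms in which $p$ is a prefix of $p'$ add up to the complex conjugate. The terms with $p=p'$ have been counted twice, and they are nonnegative. Thus $\|Bw\|^2\le2\re\langle w,Aw\rangle$, and Lemma \ref{lem:res} applies.
\end{proof}

\subsection*{Proof of the multiplier theorem}
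The symbol now depends on the whole word, so it does not commute with concatenation on the right. We will see that the commutator is bounded on $L^2$ and can be absorbed into the term $\rho$ of Lemma \ref{lem:key}.

\begin{proof}[Proof of Theorem \ref{thm:C}]
Assume that $\|m\|_{\Lambda_\alpha}\le1$ and put $\theta=e^{-\alpha/2}$. Let $x=\sum x_g\lambda_g$ and $y=\sum y_h\lambda_h$ be finite sums with $\|x\|_2=\|y\|_2=1$. We have $\|T_m(x^*)y\|_1\le1$. By Lemma \ref{lem:bil}, it suffices to prove that $\|D\|_{1,\infty}\le C$, where
\[
 D=T_m(x^*y)-T_m(x^*)\,y=\sum_{g,h}\big(m(g^{-1}h)-m(g^{-1})\big)\,\overline{x_g}\,y_h\,\lambda_{g^{-1}h}.
\]

\emph{Step 1: projecting $g$ onto the path of $h$.} For $s\in G$ define
\begin{align*}
 \Ps_s&=\big\{p\in\Ps:\ p_-=*,\ \ d([p]s,[p'])>|s|\text{ for every proper prefix }p'\text{ of }p\big\},\\
 \Q_s&=\big\{q\in\Ps:\ d(s,[q'])\ge|s|\text{ for every prefix }q'\text{ of }q\big\}.
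\end{align*}
The map $(p,s,q)\mapsto(g,h)=([p]s,[pq])$ is a bijection from the triples with $p\in\Ps_s$, $q\in\Q_s$ and $p_+=q_-$ onto $G\times G$. Indeed, the conditions say that $pq$ is the path from $*$ representing $h$, and that $p$ is the shortest among its prefixes at minimal distance from $g$. In these coordinates $g^{-1}h=s^{-1}[q]$.

Apply Lemma \ref{lem:geo}(i) to the geodesics from $e$ to $[q]$ and from $e$ to $[p]^{-1}$. We get
\begin{equation}\label{eq:add}
 \big|s^{-1}[q]\big|\ge|s|+|q|-\kappa\quad(q\in\Q_s),\qquad
 \big|[p]s\big|\ge|p|+|s|-\kappa\quad(p\in\Ps_s).
\end{equation}
Inserting \eqref{eq:add} in the definition of the Gromov product, the H\"older condition gives
\begin{align}
 \big|m(s^{-1}[q])-m(s^{-1})\big|&\le C\theta^{2|s|}&&(q\in\Q_s),\label{eq:h1}\\
 \big|m(s^{-1})-m(s^{-1}[p]^{-1})\big|&\le C\theta^{2|s|}&&(p\in\Ps_s),\label{eq:h2}\\
 \big|m(s^{-1}[qq'])-m(s^{-1}[q])\big|&\le C\theta^{2|s|+2|q|}&&(qq'\in\Q_s).\label{eq:h3}
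\end{align}
In \eqref{eq:h3} we used that $\Q_s$ is closed under taking prefixes. Conversely,
\begin{equation}\label{eq:ext}
 q\in\Q_s\ \text{and}\ |q|\ge2|s|\quad\Longrightarrow\quad qq'\in\Q_s,
\end{equation}
because every element of length at least $2|s|$ is at distance at least $|s|$ from $s$.

\emph{Step 2: writing $D$ in terms of a paraproduct.} Let $X_0(p)=y_{[p]}$ if $p_-=*$, and $X_0(p)=0$ otherwise. For $s\in G$ put
\begin{align*}
 X_{s,1}(p)&=\theta^{|s|}\,x_{[p]s}\,\chi_{\Ps_s}(p),\\
 c_{s,1}(q)&=\theta^{-|s|}\big(m(s^{-1}[q])-m(s^{-1})\big)\,\chi_{\Q_s}(q),\\
 X_{s,2}(p)&=\theta^{-|s|}\,\overline{\big(m(s^{-1})-m(s^{-1}[p]^{-1})\big)}\;x_{[p]s}\,\chi_{\Ps_s}(p),\\
 c_{s,2}(q)&=\theta^{|s|}\,\chi_{\Q_s}(q).
\end{align*}
By \eqref{eq:add}, each $X_{s,\nu}$ is finitely supported, and only finitely many are nonzero. Let $I$ consist of $0$ and of the pairs $i=(s,\nu)$ with $X_i\ne0$. For such a pair write $s_i=s$. Define $\pi$ by \eqref{eq:pi}. Adding and subtracting $m(s^{-1})$ in the definition of $D$, Step 1 gives
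\begin{equation}\label{eq:D}
 D=\sum_{i\ne0}\sum_qc_i(q)\,\pi_{i0}(q)\,\lambda_{s_i^{-1}[q]} .
\end{equation}

By \eqref{eq:add} and Lemma \ref{lem:geo}(ii), each $g$ has at most $C$ representations $g=[p]s$ with $p\in\Ps_s$ and $|s|=k$. Together with \eqref{eq:h2}, this gives $\sum_{|s_i|=k}\|X_i\|_2^2\le C\theta^{2k}$. Hence
\begin{equation}\label{eq:X}
 \|X\|\le C .
\end{equation}
The coefficients satisfy, with $k=|s_i|$,
\begin{equation}\label{eq:c}
 |c_i(q)|\le C\theta^{k}\chi_{\Q_{s_i}}(q),\qquad
 |c_i(qq')-c_i(q)|\le C\theta^{(k+|q|)/3}\chi_{\Q_{s_i}}(q).
\end{equation}
The first bound follows from \eqref{eq:h1}. In the second, both terms vanish if $q\notin\Q_{s_i}$. Otherwise it follows from the first bound when $|q|<2k$, and from \eqref{eq:ext} and \eqref{eq:h3} when $|q|\ge2k$.

Finally, \eqref{eq:add}, Lemma \ref{lem:geo}(ii) and \eqref{eq:inj} show that, for each $k$,
\begin{equation}\label{eq:mult}
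 (i,q)\longmapsto s_i^{-1}[q]\quad\text{is at most $C$-to-one on }\{(i,q):|s_i|=k,\ q\in\Q_{s_i}\}.
\end{equation}

\emph{Step 3: the resolvent equation in $\LG$.} For $\xi\in\K$, let $\Phi\xi$ be the row indexed by $I\times V$ with entries
\[
 (\Phi\xi)_{(i',v)}=\sum_{i\ne0}\ \sum_{q_+=v}c_i(q)\,\xi_{ii'}(q)\,\lambda_{s_i^{-1}[q]} .
\]
By \eqref{eq:c} and \eqref{eq:mult}, the terms with $|s_i|=k$ form a row of $L^2$-norm at most $C\theta^k\|\xi\|$. Hence $\|\Phi\xi\|_2\le C\|\xi\|$.

The row $r=\Phi\pi$ has its entries in $\CC[G]$. By \eqref{eq:D} we have $D=\sum_vr_{(0,v)}$, and so
\begin{equation}\label{eq:Dr}
 DD^*\le|V|\,rr^* .
\end{equation}

Fix $t\ge1$ and take $w$ from Proposition \ref{prp:path}(ii). By \eqref{eq:X}, $\|w\|^2\le C/t$. Let $W$ be the matrix indexed by $I\times V$ with entries
\[
 W_{(i',v),(i'',v')}=\sum_{q'_-=v,\ q'_+=v'}w_{i'i''}(q')\,\lambda_{[q']} .
\]
By \eqref{eq:inj}, $\|W\|_2=\|w\|$. Applying $\Phi$ to the equation $\pi=tw+\pi\star w$, we obtain
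\begin{equation}\label{eq:req}
 r=(t\,\Phi w+\Delta)+rW,\qquad\text{where }\Delta=\Phi(\pi\star w)-(\Phi\pi)W .
\end{equation}

\emph{Step 4: the commutator.} We claim that $\|\Delta\|_2\le C\|w\|$. The entries of $\Delta$ are
\[
 \Delta_{(i'',v')}=\sum_{i\ne0}\sum_{i'}\ \sum_{q_+=q'_-,\ q'_+=v'}\big(c_i(qq')-c_i(q)\big)\,\pi_{ii'}(q)\,w_{i'i''}(q')\,\lambda_{s_i^{-1}[q]}\,\lambda_{[q']} .
\]
Let $\Delta^{k,j}$ be the part of this sum with $|s_i|=k$ and $|q|=j$. For fixed $k$ and $j$, define nonnegative functions on $G$ by
\[
 a_{i'}(z)=\sum_{\substack{|s_i|=k,\ |q|=j\\ q\in\Q_{s_i},\ s_i^{-1}[q]=z}}|\pi_{ii'}(q)|,
 \qquad
 b_{i'i''v'}(z)=\sum_{q'_+=v',\ [q']=z}|w_{i'i''}(q')| .
\]
Each $a_{i'}$ is supported in the ball of radius $k+j$. By \eqref{eq:mult}, Proposition \ref{prp:path}(i), \eqref{eq:X} and \eqref{eq:inj},
\[
 \sum_{i'}\|a_{i'}\|_2^2\le C,\qquad\sum_{i',i'',v'}\|b_{i'i''v'}\|_2^2\le|V|\,\|w\|^2 .
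\]
By \eqref{eq:c}, the Fourier coefficients of $\Delta^{k,j}_{(i'',v')}$ are bounded in modulus by the function
\[
 C\theta^{(k+j)/3}\sum_{i'}a_{i'}*b_{i'i''v'} .
\]
Now (H3) and the Cauchy--Schwarz inequality in $i'$ give
\[
 \|\Delta^{k,j}\|_2\le C\,\theta^{(k+j)/3}(k+j+1)^N\,\|w\| .
\]
Summing over $k$ and $j$ proves the claim.

\emph{Step 5: conclusion.} Apply Lemma \ref{lem:key} to \eqref{eq:req}. For $t\ge1$,
\[
 d_r(t)^{1/2}\le\|\Phi w\|_2+t^{-1}\|\Delta\|_2+\|W\|_2\le C\|w\|\le Ct^{-1/2}.
\]
For $t<1$ we have $t\,d_r(t)\le\tau(1)=1$. None of the constants depends on $I$. By \eqref{eq:Dr}, $\|D\|_{1,\infty}\le C$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:D}]
For $a=\lambda_h$ the commutator sends $\lambda_g$ to $(m(gh)-m(g))\lambda_{gh}$. Since $(gh|g)\ge|g|-|h|$, the coefficient tends to zero as $g\to\infty$. So the commutator is compact on $L^2$, and hence from $L^p$ to $L^2$, for every $a\in\CC[G]$.

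Let $1/p+1/s=1/2$. By H\"older's inequality, the norm of the commutator from $L^p$ to $L^2$ is at most
\[
 \big(\|m\|_\infty+\|T_m:L^p\to L^p\|\big)\,\|a\|_s ,
\]
and the first factor is finite by Theorem \ref{thm:C}. Since $\CC[G]$ is dense in $L^s(\LG)$, every such commutator is a norm limit of compact operators.
\end{proof}

\subsection*{Open Problems}
The following questions are not settled by the arguments above.
\begin{enumerate}[label={\bf(P.\arabic*)},leftmargin=1.5cm]
\item Mei, Ricard and Xu \cite{MRX} proved $L^p$-bounds on free groups for the symbols $a_{n_1}^{k_1}a_{n_2}^{k_2}\cdots\mapsto m(k_1)$, where $m$ satisfies a Mikhlin condition. Are these multipliers of weak type $(1,1)$? Their symbols need not extend continuously to the boundary.
\item The proof of Theorem \ref{thm:C} uses scalar coefficients, both in Proposition \ref{prp:path}(i) and through rapid decay. Which regularity of $m$ gives the same estimate with matrix coefficients?
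\item Continuity of $m$ on $G\cup\partial G$ is not sufficient in Theorem \ref{thm:C}, already for $G=\ZZ$. What is the optimal modulus of continuity when $G$ is nonelementary?
\end{enumerate}

\end{document}
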